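# The Arveson–Douglas conjecture on strongly pseudoconvex domains and convex domains of finite type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Ω be a smoothly bounded domain that is strongly pseudoconvex or convex of finite type. We prove that every coherent analytic submodule defined near $\overline\Omega$ gives an essentially normal submodule and quotient module of the weighted Bergman spaces. No algebraicity, reducedness, smoothness or transversality is assumed. On strongly pseudoconvex domains the quotient is $p$-essentially normal for $p$ greater than the dimension of the variety, with an endpoint estimate. The proof uses a division construction resembling an inflation in which the fibres carry the ideal.

## 1. Introduction

Let $\Omega\subset\mathbb C^n$ be a bounded domain with $C^\infty$ boundary, of one of two kinds:

- **(a)** strongly pseudoconvex, in which case we put $m=2$;
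- **(b)** convex, with every complex line having order of contact at most $m$ with $\partial\Omega$, where $m\ge2$.

Let $\delta$ be the distance to $\partial\Omega$ and $\rho$ a smooth defining function. Fix $\alpha>-1$ and put $d\nu=(-\rho)^\alpha dV$. Let $A^2$ be the space of holomorphic maps $\Omega\to\mathbb C^r$ in $L^2(\nu)$.

Let $\mathcal S\subset\mathcal O^r$ be a coherent analytic subsheaf on a neighbourhood of $\overline\Omega$. Define the closed subspaces
$$\mathcal M=\{f\in A^2: f_z\in\mathcal S_z\text{ for all }z\in\Omega\},\qquad \mathcal Q=A^2\ominus\mathcal M .$$
Put $Z=\operatorname{supp}(\mathcal O^r/\mathcal S)$ and $d=\dim(Z\cap\Omega)$.

Let $\varphi_1,\varphi_2,\dots$ be functions holomorphic near $\overline\Omega$, for example the coordinates. Let $T_j$ be multiplication by $\varphi_j$ on $A^2$, and put $R_j=T_j|_{\mathcal M}$ and $S_j=P_{\mathcal Q}T_j|_{\mathcal Q}$.

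For $p\ge1$, let $\mathcal L^{p+}$ be the ideal of compact operators whose singular values satisfy $\sum_{k\le N}s_k=O(\sum_{k\le N}k^{-1/p})$. It lies in every Schatten class of exponent greater than $p$. For $p>1$ the condition means $s_k=O(k^{-1/p})$.

**Theorem A.** *In cases (a) and (b):*

1. *$\mathcal M$ is the closure of the sections of $\mathcal S$ defined near $\overline\Omega$.*
2. *For $\varphi\in C^1(\overline\Omega)$ and $f\in\mathcal M$,*
$$\operatorname{dist}_{L^2(\nu)}(\varphi f,\mathcal M)\le C\|\bar\partial\varphi\|_\infty\|\delta^{1/m}f\|_{L^2(\nu)}.$$
3. *The commutators $[R_i^*,R_j]$ and $[S_i^*,S_j]$ belong to $\mathcal L^{(nm/2)+}$.*

**Theorem B.** *In case (a), if $d\ge1$, then $[S_i^*,S_j]\in\mathcal L^{d+}$.*

If Ω is convex and $\mathcal S$ is generated by polynomials, then (1), Cartan's Theorem B and the Oka–Weil theorem show that $\mathcal M$ is the closure of the polynomial module. For $d\geq 2$ the decay $k^{-1/d}$ in Theorem B is optimal, as the ideal $(z_{d+1},\dots,z_n)$ on the ball shows.

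### Previous results

Arveson [1] posed the essential normality problem on the ball. Douglas [8, Conjectures 6 and 7] conjectured $p$-essential normality for $p>n$ on all smooth strongly pseudoconvex domains, singling out closures of ideals of functions holomorphic near $\overline\Omega$. For polynomial ideals on the ball he conjectured the range $p>d$ for the quotient [8, Conjecture 9]. The best results known to us are the following.

- **Homogeneous modules on the ball.** The conjecture, including the endpoint, was proved by Bruce and Dor-On [3] and by Ding, Fang and Tang [6].
- **Polynomial modules on the ball.** Ding, Fang and Tang [7] treat the Drury–Arveson and weighted Bergman spaces. For the quotient they obtain all $p$ greater than the dimension of the affine support. They do not obtain the endpoint in general.
- **Strongly pseudoconvex domains.** Douglas, Guo and Wang [9] treat principal ideals, for $p>n$. Ding [5] treats varieties that are smooth and transversal at the boundary, following work on the ball by Engliš–Eschmeier, Douglas–Tang–Yu, Douglas–Wang and Wang–Xia.
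- **Weakly pseudoconvex domains.** Jabbari and Tang [14] treat monomial ideals on egg domains.

### What is new

Theorem A proves Douglas's conjecture on every smooth strongly pseudoconvex domain, for all coherent ideals and modules defined near the closure. It also extends essential normality to convex domains of finite type. For non-algebraic ideals it is new even on the ball. Theorem B gives the dimension-dependent range in the same generality in case (a), and its endpoint is new even for polynomial ideals in the Bergman space of the ball.

In particular, the class in $K_1(Z\cap\partial\Omega)$ that Douglas constructed conditionally [8, Theorem 3] exists for every variety defined near $\overline\Omega$. We do not treat the Hardy or Drury–Arveson spaces, or varieties that do not extend across $\partial\Omega$.

### Method

Čučković, Şahutoğlu and Zeytuncu [4] prove compactness results for weighted Hankel operators by Forelli–Rudin inflation. They absorb the weight into the fibres of a domain over Ω, solve $\bar\partial$ there, restrict to the zero section, and patch local solutions.

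Like them, we obtain compactness by solving $\bar\partial$. Our division construction resembles an inflation, with the *ideal* in the fibres. Our inflated domain is $\{(z,y):z\in\Omega,\ y\in E_z\}$, where $E_z$ is an ellipsoid centred at $z$. Each $f\in\mathcal M$ extends with bounds from the section $y=z$ to a function which, along every fibre, lies in one fixed finite-dimensional space of sections of $\mathcal S$ (Theorem 8). Solving $\bar\partial$ in $z$ then preserves membership in $\mathcal S$.

Deducing essential normality from division estimates is an idea of Shalit [16] and Y. Wang [17]. Degreewise limits of polynomial modules, as in Lemma 5, are used in [3]. Uniform polynomial division and point-dependent coefficient norms are used in [6, 7]. The passage to analytic sheaves is Proposition 7.

**Conventions.** The constants in $\lesssim$ and $\approx$, and exponents written $C$, do not depend on the points or functions being estimated. We write $|E|$ for volume and $\mathbb B$ for the unit ball. The set $U$ is a connected Stein neighbourhood of $\overline\Omega$, and $K\subset U$ is a compact neighbourhood of $\overline\Omega$. Both may be shrunk finitely many times.

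## 2. Geometry

Given Hermitian norms $|\cdot|_w$ on $\mathbb C^n$, for $w\in\Omega$, write
$$E_w(\sigma)=\{z:|z-w|_w<\sigma\},\qquad E_w=E_w(1),\qquad \Lambda(z,w)=1+|z-w|_w .$$

**Lemma 1.** *There are such norms, continuous in $w$, and constants $\kappa,c>0$ with the following properties.*

- **(G1)** $\delta(w)^{-1/m}|\xi|\lesssim|\xi|_w\lesssim\delta(w)^{-1}|\xi|$.
- **(G2)** *$E_w\subset\Omega$, and $\delta\approx\delta(w)$ on $E_w$.*
- **(G3)** *For $z,w\in\Omega$,*
$$\Lambda(z,w)^{-\kappa}|\xi|_w\lesssim|\xi|_z\lesssim\Lambda(z,w)^\kappa\frac{\delta(w)}{\delta(z)}|\xi|_w .$$
- **(G4)** *For $a\in\Omega$ put $\Omega_a=\{\operatorname{dist}(\cdot,\Omega)<c\delta(a)\}$. There are a holomorphic function $\Phi_a$ on $\Omega_a$ and a holomorphic covector $h_a$ on $\Omega_a\times\Omega_a$ with*
$$\Phi_a(z)-\Phi_a(w)=h_a(z,w)\cdot(z-w),\qquad |\Phi_a(a)|\lesssim1,\qquad|\Phi_a(z)|\gtrsim\Lambda(z,a),$$
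$$|h_a(z,w)\cdot\xi|\lesssim(\Lambda(z,a)+\Lambda(w,a))^\kappa|\xi|_a .$$

*Proof in case (a).* We use Fornæss's embedding theorem [12]. It gives a holomorphic embedding $\Psi$ of a neighbourhood of $\overline\Omega$ into some $\mathbb C^{n'}$, and a smooth $\tilde\varrho$ with positive definite real Hessian on a convex neighbourhood of $\Psi(\overline\Omega)$, such that $\varrho=\tilde\varrho\circ\Psi$ is a defining function. Put
$$|\xi|_{x,t}^2=t^{-1}|\xi|^2+t^{-2}|\partial\varrho(x)\cdot\xi|^2,\qquad|\xi|_w=A|\xi|_{w,|\varrho(w)|}.$$
Then (G1) is clear, and (G2) follows from Taylor's formula if $A$ is large.

Put $t=|\varrho(w)|$, $s=|\varrho(z)|$ and $\Lambda=\Lambda(z,w)$. Taylor's formula gives $s\lesssim\Lambda^2t$ and $|\partial\varrho(z)-\partial\varrho(w)|\lesssim\Lambda t^{1/2}$. So $|\cdot|_{z,t}$ and $|\cdot|_{w,t}$ agree within a factor $C\Lambda$. The ratio $|\xi|_{z,s}/|\xi|_{z,t}$ lies between $1$ and $t/s$. This proves (G3).

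For (G4), put $t=|\varrho(a)|$ and
$$\Phi_a(z)=2-2t^{-1}\partial\tilde\varrho(\Psi(a))\cdot(\Psi(z)-\Psi(a)).$$
For small $c$, strong convexity gives
$$\operatorname{Re}\Phi_a(z)\ge1-\varrho(z)/t+c_1|z-a|^2/t\ge\tfrac12+c_1|z-a|^2/t\quad\text{on }\Omega_a .$$
Also $\Phi_a(z)=2-2t^{-1}\partial\varrho(a)\cdot(z-a)+O(|z-a|^2/t)$. Together these give the lower bound.

By Hefer's lemma, $\Psi(z)-\Psi(w)=H(z,w)(z-w)$ with $H$ holomorphic on $U\times U$. The resulting covector is
$$h_a=t^{-1}\bigl(-2\partial\varrho(a)+O(|z-a|+|w-a|)\bigr),$$
which has the required bound.

*Proof in case (b).* Let $\varrho$ be a smooth convex defining function on $\mathbb C^n$. Let $N_w$ be the norm whose open unit ball is
$$\{\xi:w+\lambda\xi\in\Omega\text{ for all }|\lambda|\le1\}.$$
Let $|\cdot|_w$ be twice the Hermitian norm defined by the inscribed John ellipsoid of this ball. Then $|\cdot|_w\approx N_w$, and (G2) follows from the concavity of $\delta$.

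For $w$ near $\partial\Omega$ and $|e|=1$, put $u(\lambda)=\varrho(w+\lambda e)-\varrho(w)$. Let $u_{ij}$ be its Taylor coefficients in $\lambda,\bar\lambda$. Finite type and compactness give $\sum_{1\le i+j\le m}|u_{ij}|\gtrsim1$. Hence, for $0<s\le2\operatorname{diam}\Omega$,
$$\max_{|\lambda|\le s}u=\max_{|\lambda|\le s}|u|\approx\sum_{1\le i+j\le m}|u_{ij}|s^{i+j}.$$
The equality holds because $u(-\lambda)\ge-u(\lambda)$. The comparison holds for small $s$ by Taylor's formula, and otherwise because both sides are $\approx1$.

At $s=1/N_w(e)$ the left side is at most $|\varrho(w)|$. This gives (G1), and also
$$|\varrho(w+\lambda(z-w))|\lesssim\Lambda^m\delta(w)\qquad(z\in\Omega,\ |\lambda|\le2,\ \Lambda=\Lambda(z,w)).$$
Both conclusions are trivial for $w$ in a compact subset of Ω.

If $N_z(\xi)<1$ and $|\lambda|\le1$, then
$$\varrho(w+\lambda\xi/2)\le\tfrac12\varrho(z+\lambda\xi)+\tfrac12\varrho(2w-z)\le C\Lambda^m\delta(w).$$
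Convexity along segments from $w$ now gives $N_w(\xi)\lesssim\Lambda^m$. Likewise, if $N_w(\xi)<1$, then $\varrho(z+\lambda\xi/2)\le\frac12\varrho(2z-w)\le C\Lambda^m\delta(w)$, so $N_z(\xi)\lesssim\Lambda^m\delta(w)/\delta(z)$. This proves (G3).

Finally, $N_a(\xi)$ is the maximum of $|\ell(\xi)|$ over complex linear forms $\ell$ with $\operatorname{Re}\ell\le1$ on $\Omega-a$. Choose such forms $\ell_1,\dots,\ell_n$ with determinant of maximal modulus. Cramer's rule gives $N_a\le\sum|\ell_j|$. Take $c=1/2$ and
$$\Phi_a(z)=\prod_j\bigl(2-\ell_j(z-a)\bigr).$$
Each factor has real part at least $1/2$ on $\Omega_a$, which gives the lower bound. Telescoping the product gives $h_a$. ∎

By (G2) and (G3), $|\cdot|_z\approx|\cdot|_w$ for $z\in E_w$. So the metric is slowly varying, and [13, §1.4] gives the following. For each $0<\eta<1$ there is a smooth partition of unity $\{\chi_a\}$, indexed by a discrete subset of Ω, such that $\operatorname{supp}\chi_a\subset E_a(\eta)$, $|d\chi_a\cdot\xi|\lesssim|\xi|_a$, and the $E_a$ have bounded overlap. The constants depend on $\eta$.

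Note also that (G3) implies $\delta(z)\lesssim\Lambda(z,w)^{2\kappa}\delta(w)$.

**Lemma 2.** *Let $\beta>-1$. For large $N$, the kernel*
$$k_N(z,w)=\Lambda(z,w)^{-N}|z-w|_w^{1-2n}|E_w|^{-1}$$
*acts boundedly on $L^2(\Omega,\delta^\beta dV)$ by integration against $dV(w)$.*

*Proof.* We claim that for $R\ge1$, $s>-1$ and $\epsilon>0$,
$$\int_{\Omega\cap E_w(R)}\delta^s\,dV\lesssim R^C\delta(w)^s|E_w|,\qquad\int_{\Lambda(z,w)\le R}\frac{\delta(w)^{-\epsilon}}{|E_w|}\,dV(w)\lesssim R^C\delta(z)^{-\epsilon}.\tag{1}$$

In the first estimate only $s<0$ and the region $\delta\le\delta(w)$ need attention. If $R\delta(w)^{1/m}$ exceeds a small fixed constant, then $|E_w|\gtrsim R^{-2nm}$, and it suffices that $\delta^s$ is integrable.

Otherwise $E_w(R)$ lies in a small ball about the boundary point nearest to $w$. Integrate along real lines parallel to the normal at that point. Each line contributes $O(\delta(w)^{s+1})$. By (G1), the projection of $E_w(R)$ along these lines has measure $O(R^{2n-1}|E_w|/\delta(w))$. The first estimate follows.

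For the second, consider the points $w$ with $\Lambda(z,w)\le R$ and $t\le\delta(w)<2t$. Choose $z'\in\Omega$ with $|z'-z|\lesssim t$ and $\delta(z')\gtrsim t$. Then $\Lambda(z',w)\lesssim R$, and by (G3) the norms at $z'$ and $w$ agree within a factor $CR^\kappa$. So the integral of $|E_w|^{-1}$ over these points is $O(R^C)$. Now sum over dyadic $t\gtrsim R^{-2\kappa}\delta(z)$.

Sum (1) over dyadic $R$. Where $|z-w|_w<1$, the norms at $z$ and $w$ are comparable and the singularity is integrable. We obtain
$$\int k_N(z,w)\delta(z)^{s}dV(z)\lesssim\delta(w)^{s},\qquad\int k_N(z,w)\delta(w)^{-\epsilon}dV(w)\lesssim\delta(z)^{-\epsilon}.$$
Apply Schur's test with $s=\beta-\epsilon>-1$. ∎

## 3. Tempered norms and inflation

A *tempered space* is a finite-dimensional vector space $W$ with a continuous family of norms $\|\cdot\|_z$, $z\in\Omega$, such that
$$\|v\|_z\lesssim\Lambda(z,w)^C\|v\|_w\qquad(z,w\in\Omega).$$
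The norms are then comparable on each $E_w$. Comparison with a fixed base point gives, for any fixed norm $|\cdot|$ on $W$,
$$\delta(w)^C|v|\lesssim\|v\|_w\lesssim|v|.\tag{2}$$

We measure a $W$-valued form at $z$ by the supremum of its $\|\cdot\|_z$-norm on $|\cdot|_z$-unit vectors. By (G3) these norms are again tempered. Let $L^2_\beta(W)$ denote the functions or forms $\psi$ with $\int\|\psi(z)\|_z^2\delta(z)^\beta dV<\infty$.

**Lemma 3.** *Let $W$ be tempered and $\beta>-1$.*

1. *If $\psi\in L^2_\beta(W)$ is a $\bar\partial$-closed $(0,j)$-form with $j\ge1$, then $\psi=\bar\partial u$ with $\|u\|\lesssim\|\psi\|$ in $L^2_\beta(W)$.*
2. *For large $N$ there is a scalar kernel $p(z,w)$ with the following properties. It is holomorphic in $z$ for $\operatorname{dist}(z,\Omega)<c'\delta(w)$, and satisfies $|p|\lesssim\Lambda(z,w)^{-N}|E_w|^{-1}$ there. Its integral operator $\mathcal P$ is bounded on $L^2_\beta(W)$ and fixes the holomorphic elements.*

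*Proof.* Fix a partition $\{\chi_a\}$. Regard $h_a$ as a $(1,0)$-form in $w$, and put
$$\Theta=-\sum_a\chi_a(w)\frac{h_a(z,w)}{\Phi_a(z)},\qquad s=\sum_a\chi_a(w)\,\partial_w|w-z|_a^2 .$$
Then $s\cdot(w-z)\approx|z-w|_w^2$, and
$$G:=1+\Theta\cdot(z-w)=\sum_a\chi_a(w)\frac{\Phi_a(w)}{\Phi_a(z)}.$$

We use the weighted Koppelman formula of Berndtsson and Andersson [2]. For an integer $l>n$ and suitable constants $c_k$, take the kernels
$$\sum_{k=0}^{n-1}c_kG^{l-k}\frac{s\wedge(\bar\partial\Theta)^k\wedge(\bar\partial s)^{n-1-k}}{(s\cdot(w-z))^{n-k}},\qquad c_nG^{l-n}(\bar\partial\Theta)^n,$$
where $\bar\partial$ acts in both variables. With the usual sign conventions they define operators $\mathcal K$ and $\mathcal P$ such that
$$\psi=\bar\partial\mathcal K\psi+\mathcal K\bar\partial\psi+\mathcal P\psi\tag{3}$$
for smooth compactly supported $(0,j)$-forms. Since $\Theta$ is holomorphic in $z$, we have $\mathcal P\psi=0$ for $j\ge1$.

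To estimate the kernels at $(z,w)$, use $|\cdot|_w$-orthonormal linear coordinates in both variables. By (G4),
$$|G|\lesssim\Lambda^{-1},\qquad|\bar\partial\Theta|\lesssim\Lambda^\kappa,\qquad|s|\lesssim|z-w|_w,\qquad|\bar\partial s|\lesssim\Lambda .$$
The volume element in these coordinates is a constant times $dV(w)/|E_w|$. Passing from the norms at $w$ to those at $z$ costs a fixed power of $\Lambda$. So for any $N$ and sufficiently large $l$, the kernel of $\mathcal P$ has the stated bound, and
$$\|\mathcal K\psi(z)\|_z+\|\mathcal P\psi(z)\|_z\lesssim\int k_N(z,w)\|\psi(w)\|_w\,dV(w).$$
By Lemma 2 both operators are bounded on $L^2_\beta(W)$. By mollification, (3) holds for compactly supported $\psi$ with $\psi,\bar\partial\psi\in L^2$.

Let $\theta_t=\sum_{\delta(a)>t}\chi_a$. For closed $\psi\in L^2_\beta(W)$, dominated convergence gives $\theta_t\psi\to\psi$ and $\bar\partial\theta_t\wedge\psi\to0$ in $L^2_\beta(W)$ as $t\to0$. Applying (3) to $\theta_t\psi$ proves both assertions. ∎

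The next lemma uses Bautin's classical argument with the ideal of Taylor coefficients.

**Lemma 4.** *Let $V$ be a finite-dimensional space of holomorphic maps from $U$ to a finite-dimensional space $W$. There is an integer $D$ with the following property. If $x,b\in\Omega$ and $E=\{y:|y-x|_b<\sigma\}\subset K$, then for every norm on $W$,*
$$\|v(y)\|\le C_\sigma(1+|y-x|_b)^D\sup_E\|v\|\qquad(v\in V,\ y\in K).$$
*The constant does not depend on $x$, $b$ or the norm.*

*Proof.* By duality it suffices to treat the scalar space spanned by the components of the elements of $V$. Write
$$v(x+\lambda e)=\sum_j c_j(v,x,e)\lambda^j .$$
The $c_j$ are holomorphic in $(v,x,e)$. At each parameter point, finitely many of their germs generate the ideal of all of them. By Krull's intersection theorem, the germ of $v(x+\lambda e)$ in the variables $(v,x,e,\lambda)$ is a combination of these finitely many $c_j$.

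The set $|v|=|e|=1$, $x\in\overline\Omega$ is compact. So there are $D_0$ and $r_0>0$ with
$$|v(x+\lambda e)|\lesssim\max_{j\le D_0}|c_j|\qquad(|\lambda|\le2r_0).$$
Cauchy's estimates for the tail then give $|v(x+\lambda e)|\lesssim\max_{j\le D_0}|c_j||\lambda|^j$ for $|\lambda|\le r_0$. Also $|c_j|(\sigma/|e|_b)^j\le\sup_E|v|$. This proves the lemma for $|y-x|\le r_0$.

For $|y-x|>r_0$, finite dimensionality and the identity theorem give
$$|v(y)|\lesssim\sup_{B(x,r_0)}|v|\le C_\sigma\delta(b)^{-D_0}\sup_E|v|.$$
In this range $\delta(b)^{-1}\lesssim|y-x|_b^m$ by (G1). ∎

**Inflation.** Let $W$ be tempered and $V\subset\mathcal O(U,W)$ finite-dimensional. Give $V$ the *inflated norms*
$$\|v\|_z=\sup_{y\in E_z}\|v(y)\|_z .$$
For $y\in E_z$, (G3) gives $\Lambda(y,w)\lesssim\Lambda(z,w)^C$. So Lemma 4 shows that **$V$ is again tempered**. The evaluation $v\mapsto v(z)$ is holomorphic in $z\in U$, and it is contractive for the norms at $z\in\Omega$.

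## 4. Local division without loss

**Lemma 5.** *Given $k,r,D$, there is $N$ with the following property. Let $P$ be any $r\times k$ matrix of polynomials on $\mathbb C^n$ of degree at most $D$. Let $g\in\mathcal O(\mathbb B)^k$ satisfy $|g|,|Pg|\le1$. Then*
$$g=\sum_{i=1}^Nc_ig_i\quad\text{on }N^{-1}\mathbb B,$$
*where the $c_i$ are holomorphic with $|c_i|\le N$, and the $g_i$ are polynomial vectors of degree at most $N$ with $|g_i|,|Pg_i|\le N$ on $\mathbb B$.*

No bound on the coefficients of $P$ is assumed.

*Proof.* Suppose that $(P_\ell,g^\ell)$ is a counterexample for $N=\ell$. Homogenize the columns of $\binom{I}{P_\ell}$ to degree $D$. Let $G_\ell\subset\mathbb C[\zeta_0,\dots,\zeta_n]^{k+r}$ be the graded module that they generate. After passing to a subsequence, each graded piece of $G_\ell$ converges in a Grassmannian. The limits form a graded module $G$.

Let the columns of $A$ be finitely many homogeneous generators of $G$. Approximating them in $G_\ell$ gives matrices $A_\ell\to A$. In each fixed degree, lower semicontinuity of rank shows that $A_\ell$ maps onto the corresponding piece of $G_\ell$ for large $\ell$, with the same rank as $A$. There are two consequences.

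- Taking degree $D$, we have $\operatorname{im}A_\ell=G_\ell$ for large $\ell$.
- The kernels converge in each degree. So if the columns of $A'$ are homogeneous generators of $\ker A$, there are $A'_\ell\to A'$ with $A_\ell A'_\ell=0$.

Set $\zeta_0=1$. The identity $\ker A=\operatorname{im}A'$ persists for polynomials, and by flatness for holomorphic germs. Douady's theorem on privileged neighbourhoods [10, §7] now gives a compact polycylinder $\Pi\subset\mathbb B$, with $0$ in its interior, such that $\ker A=\operatorname{im}A'$ and $A$ has closed range on the Banach spaces of functions continuous on $\Pi$ and holomorphic inside.

By the open mapping theorem, each vector $c$ of such functions admits $e$ with
$$\|c-A'e\|\le C\|Ac\|,\qquad\|e\|\le C\|c\|.$$
Then $c'=c-A_\ell'e$ satisfies $A_\ell c'=A_\ell c$. For large $\ell$ it also satisfies $\|c'\|\le C\|A_\ell c\|+\frac12\|c\|$.

The vector $(g^\ell,P_\ell g^\ell)$ lies in the range of $A_\ell$. Iterating the last inequality gives it a preimage bounded independently of $\ell$. The columns of $A_\ell$ have the form $(g_i,P_\ell g_i)$, and their number, degrees and coefficients are bounded. This contradicts the choice of $(P_\ell,g^\ell)$ for large $\ell$. ∎

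We use the following standard diagram chase twice.

**Descent.** Let $B_0,\dots,B_n$ be holomorphic matrices with $B_jB_{j+1}=0$. Let $\psi_j$ be $(0,j)$-forms with
$$B_0\psi_0=f,\qquad B_j\psi_j=\bar\partial\psi_{j-1}\quad(1\le j\le n).\tag{4}$$
Solve $\bar\partial u_{n-1}=\psi_n$, and then $\bar\partial u_{j-1}=\psi_j-B_{j+1}u_j$ for $j=n-1,\dots,1$. The first right side is closed by degree, and the others by (4). Then $\psi_0-B_1u_0$ is holomorphic, and $B_0$ maps it to $f$.

Now let $\mathcal F\subset\mathcal O\otimes W$ be coherent near $\overline\Omega$. After shrinking $U$, Cartan's Theorem A gives an exact sequence
$$\mathcal O^{k_n}\xrightarrow{B_n}\cdots\xrightarrow{B_1}\mathcal O^{k_0}\xrightarrow{B_0}\mathcal F\to0 .$$
For an ellipsoid $E=x+L\mathbb B$, with $L$ complex linear and invertible, write $\epsilon E=x+\epsilon L\mathbb B$. We first divide with a polynomial loss.

**Lemma 6.** *If $E\subset K$ and $f\in\mathcal F(E)$ satisfies $|f|\le1$, then $f=B_0g$ on $\frac14E$, with $g$ holomorphic and $|g|\lesssim(1+\|L^{-1}\|)^C$.*

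*Proof.* We use two theorems of Malgrange [15, Chapter VI]: smooth germs are flat over analytic germs, and an analytic matrix has closed range on $C^\infty(U)$. Thus the sequence remains exact on smooth functions, and every $B_j$ has closed range.

By the open mapping theorem for Fréchet spaces, for each $l$ there is $l'$ with the following property. Each $\phi\in\operatorname{im}B_j$ supported in $K$ has a preimage $\psi$ with $\|\psi\|_{C^l(K)}\lesssim\|\phi\|_{C^{l'}}$.

Fix cutoffs $\theta_0,\dots,\theta_n\in C_c^\infty(\mathbb B)$, all equal to $1$ on $\frac12\mathbb B$, with $\theta_{j-1}=1$ near $\operatorname{supp}\theta_j$. Transport them to $E$. Solve successively
$$B_0\psi_0=\theta_0f,\qquad B_j\psi_j=\theta_j\bar\partial\psi_{j-1}.$$
The first equation is solvable by a partition of unity. The others are solvable because $B_{j-1}$ annihilates their right sides.

Choose the orders of differentiability backwards from $j=n$. Cauchy's estimates for $f$ then give $\sup_K|\psi_j|\lesssim(1+\|L^{-1}\|)^C$ for all $j$.

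On $\frac12E$ we have (4). Perform the descent there with Hörmander's $L^2$ estimate, whose constant on a convex domain depends only on the diameter. The mean value inequality on $\frac14E$ costs a further factor $C|\det L|^{-1}$. ∎

The loss can be removed, because a sufficiently high Taylor remainder of $B_0$ compensates for it.

**Proposition 7.** *Let $W$ be tempered and $\mathcal F\subset\mathcal O\otimes W$ coherent near $\overline\Omega$. There are a finite-dimensional space $V\subset\mathcal F(U)$ and constants $\epsilon,\sigma_*\in(0,\frac12)$ with the following property.*

*Let $x,b\in\Omega$, $0<\sigma\le\sigma_*$ and $E=\{y:|y-x|_b<\sigma\}$. Let $f\in\mathcal F(E)$ satisfy $\|f\|_b\le1$ on $E$. Then there is a holomorphic map $F:\epsilon E\to V$ with*
$$F(z)(z)=f(z),\qquad\|F(z)(y)\|_b\lesssim1\qquad(z\in\epsilon E,\ y\in E).$$

*Proof.* Write $E=x+L\mathbb B$ and $t=\|L\|$. By (G1), $t\lesssim\sigma\delta(b)^{1/m}$. So for small $\sigma_*$ we have $t<1$ and $E\subset K$. Moreover $\delta(b)\ge\sigma\delta(b)\gtrsim t^m$. Hence (G1) and (2) give
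$$\|L^{-1}\|\lesssim t^{-m},\qquad t^C|\cdot|\lesssim\|\cdot\|_b\lesssim|\cdot| .$$
By Lemma 6 there is a fixed integer $\mu$ such that $f=B_0g$ on $\frac14E$ with $|g|\lesssim t^{-\mu}$.

Let $B^x$ be the Taylor polynomial of $B_0$ at $x$ of degree $\mu$. Then $|B_0-B^x|\lesssim t^\mu$ on $E$. By John's theorem, choose a linear isomorphism $T:W\to\mathbb C^{\dim W}$ with $|Tv|\approx\|v\|_b$, with constants depending only on $\dim W$. In the variable $\zeta(y)=4L^{-1}(y-x)$, put
$$\tilde g(\zeta)=t^\mu g(y),\qquad P(\zeta)=t^{-\mu}TB^x(y).$$
Both $\tilde g$ and $P\tilde g=Tf+T(B^x-B_0)g$ are uniformly bounded on $\mathbb B$.

Lemma 5 gives $\tilde g=\sum_{i\le N}c_ig_i$ on $N^{-1}\mathbb B$, with $N$ fixed and $|c_i|\lesssim1$. The polynomials $g_i$ and $Pg_i$ have bounded degrees, so they are uniformly bounded on $4\mathbb B$ as well.

Let $V$ consist of the sections $B_0h$, where $h$ is a polynomial vector of degree at most $N$. Put $v_i(y)=t^{-\mu}B_0(y)g_i(\zeta(y))$. Then $v_i\in V$, and
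$$Tv_i=Pg_i+t^{-\mu}T(B_0-B^x)g_i$$
is uniformly bounded on $E$. Take $F(z)=\sum c_i(\zeta(z))v_i$ and $\epsilon=1/(4N)$. ∎

## 5. Extension to the inflated domain

**Theorem 8.** *There is a finite-dimensional space $V\subset\mathcal S(U)$, equipped with its inflated norms, with the following property. For every $\beta>-1$ and every $f\in\mathcal S(\Omega)\cap L^2(\delta^\beta dV)$ there is a holomorphic map $F:\Omega\to V$ with*
$$F(z)(z)=f(z),\qquad\int_\Omega\sup_{y\in E_z}|F(z)(y)|^2\,\delta(z)^\beta dV(z)\lesssim\int_\Omega|f|^2\delta^\beta dV .$$

*Proof.* Let $V_{-1}=\mathbb C^r$ with its constant norm, and let $\mathcal S_0=\mathcal S$. For $j=0,\dots,n$, apply Proposition 7 to $\mathcal S_j\subset\mathcal O\otimes V_{j-1}$. Call the resulting space $V_j$, and give it the inflated norms. Let
$$B_j:\mathcal O\otimes V_j\to\mathcal O\otimes V_{j-1},\qquad B_j(z)v=v(z),$$
and put $\mathcal S_{j+1}=\ker B_j$. Each $V_j$ is tempered and each $\mathcal S_j$ is coherent. The $B_j$ are pointwise contractive, and $B_jB_{j+1}=0$. Take $\epsilon$ and $\sigma_*$ valid for all $j$.

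Choose $C_0\geq1$ such that $E_a(\sigma/C_0)\subset E_{a'}(\sigma)$ whenever $\sigma\le1$ and $E_a(\sigma/C_0)$ meets $E_{a'}(\sigma/C_0)$. Put $\sigma_j=\sigma_*(\epsilon/C_0)^{j+1}$, and take a partition $\{\chi_a\}$ with $\eta=\sigma_n$.

Consider the tuples $(a_0,\dots,a_j)$ for which the supports of the $\chi_{a_i}$ have a common point. We construct holomorphic maps $F_{a_0\dots a_j}:E_{a_0}(\sigma_j)\to V_j$ with
$$B_0F_{a_0}=f,\qquad B_jF_{a_0\dots a_j}=\sum_{i=0}^j(-1)^iF_{a_0\dots\widehat{a_i}\dots a_j}\quad(j\geq 1),$$
$$\sup\|F_{a_0\dots a_j}\|_{a_0}\lesssim\sum_i\sup_{E_{a_i}(1/2)}|f| .$$

For $j=0$, apply Proposition 7 to $f$ on $E_{a_0}(\sigma_*/C_0)$. For $j\ge1$, the alternating sum is defined on $E_{a_0}(\sigma_{j-1}/C_0)$ and is annihilated by $B_{j-1}$. It is therefore a section of $\mathcal S_j$, and Proposition 7 applies again. At each step Lemma 4 converts the resulting bound into a bound for the inflated norm.

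Put
$$\psi_j=\sum F_{a_0\dots a_j}\,\chi_{a_0}\,\bar\partial\chi_{a_1}\wedge\dots\wedge\bar\partial\chi_{a_j}.$$
Since $\sum\chi_a=1$ and $\sum\bar\partial\chi_a=0$, these forms satisfy (4). The mean value inequality gives $|E_a|\sup_{E_a(1/2)}|f|^2\lesssim\int_{E_a}|f|^2dV$. With bounded overlap, this yields
$$\|\psi_j\|_{L^2_\beta(V_j)}\lesssim\|f\|_{L^2(\delta^\beta dV)}.$$
Perform the descent using Lemma 3(1). It gives the required $F=\psi_0-B_1u_0$, with $V=V_0$. ∎

## 6. Proof of Theorem A

From now on, unmarked norms and inner products of $\mathbb C^r$-valued functions are those of $L^2(\nu)$.

**(1)** Given $f\in\mathcal M$, take $F$ from Theorem 8 with $\beta=\alpha$. In the notation of Lemma 3, the maps $F_t=\mathcal P(\theta_tF)$ are holomorphic near $\overline\Omega$ and tend to $F$ in $L^2_\alpha(V)$. So the functions $z\mapsto F_t(z)(z)$ are sections of $\mathcal S$ near $\overline\Omega$, and they tend to $f$.

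**(2)** Take $F$ from Theorem 8 with $\beta=\alpha+2/m$. By (G1), the closed form $F\bar\partial\varphi$ has norm $\lesssim\|\bar\partial\varphi\|_\infty\|\delta^{1/m}f\|$ in $L^2_\alpha(V)$. Lemma 3 gives a solution of $\bar\partial u=F\bar\partial\varphi$ with the same bound.

The map $\varphi F-u$ is holomorphic and $V$-valued. Its restriction to $y=z$ is $\varphi(z)f(z)-u(z)(z)$, which therefore belongs to $\mathcal M$. Since $|u(z)(z)|\le\|u(z)\|_z$, the estimate follows.

**(3)** Let $J:A^2\to L^2(\nu)$ be multiplication by $\delta^{1/m}$. For a closed subspace $\mathcal H\subset A^2$ with orthonormal basis $(e_k)$, put $K_{\mathcal H}(z)=\sum|e_k(z)|^2$. We claim that, for $q\ge1$,
$$\int_{\delta>t}K_{\mathcal H}\,d\nu\lesssim t^{-q}\quad\Longrightarrow\quad P_{\mathcal H}J^*J|_{\mathcal H}\in\mathcal L^{(qm/2)+}.\tag{5}$$
Indeed, for any orthonormal $e_1,\dots,e_N\in\mathcal H$,
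$$\sum_{k\le N}\|Je_k\|^2=\int_0^{C}\int_{\delta^{2/m}>s}\sum_{k\le N}|e_k|^2\,d\nu\,ds\lesssim\int_0^C\min(N,s^{-qm/2})\,ds\lesssim\sum_{k\le N}k^{-2/(qm)} .$$
Ky Fan's principle gives (5).

Put $\gamma=n+1+\alpha$. Around $z$ there is a polydisc with normal radius $\approx\delta(z)$ and tangential radii $\approx\delta(z)^{1/2}$, on which $\delta\approx\delta(z)$. The mean value inequality gives $K_{A^2}\lesssim\delta^{-\gamma}$. So (5) applies to $A^2$ with $q=n$.

Let $H_j=(1-P_{A^2})\bar\varphi_j|_{A^2}$ and $X_j=P_{\mathcal Q}\bar\varphi_j|_{\mathcal M}$. Then $[T_i^*,T_j]=H_j^*H_i$. The block decomposition on $\mathcal M\oplus\mathcal Q$ gives
$$[R_i^*,R_j]=P_{\mathcal M}H_j^*H_i|_{\mathcal M}+X_j^*X_i,\qquad[S_i^*,S_j]=P_{\mathcal Q}H_j^*H_i|_{\mathcal Q}-X_iX_j^* .\tag{6}$$
Part (2), applied to $\mathcal O^r$ and to $\mathcal S$, gives $\|H_jf\|\lesssim\|Jf\|$ and $\|X_jf\|\lesssim\|Jf\|$. So each product in (6) has singular values $s_{2k-1}\lesssim s_k(J)^2$. This proves (3). ∎

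## 7. Proof of Theorem B

Now Ω is strongly pseudoconvex and $J$ is multiplication by $\delta^{1/2}$. We will prove
$$\|X_j^*g\|\lesssim\|Jg\|\quad(g\in\mathcal Q),\qquad\int_{\delta>t}K_{\mathcal Q}\,d\nu\lesssim t^{-d}.\tag{7}$$
By the first estimate, both products in the formula (6) for $[S_i^*,S_j]$ satisfy $s_{2k-1}\lesssim s_k(J|_{\mathcal Q})^2$. The second estimate and (5) then give the theorem.

### Step 1. The first estimate

Let $f\in\mathcal M$, and take $F$ from Theorem 8 with $\beta=\alpha$. The function $h(z)=\mathcal P(\bar\varphi_jF)(z)(z)$ belongs to $\mathcal M$. Put
$$u(z)=\overline{\varphi_j(z)}f(z)-h(z)=\int\bigl(\overline{\varphi_j(z)}-\overline{\varphi_j(w)}\bigr)\,p(z,w)\,F(w)(z)\,dV(w).$$
The first factor in the integrand is $O(\delta(w)^{1/2}\Lambda(z,w))$ and is annihilated by $\partial_z$. By Lemmas 3 and 4,
$$|p(z,w)F(w)(z)|\lesssim\Lambda(z,w)^{D-N}|E_w|^{-1}\|F(w)\|_w$$
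for $z$ within a small multiple of $\delta(w)$ of Ω. By Cauchy's estimate, a $z$-derivative costs a factor $\delta(w)^{-1}$.

For large $N$ the integrals converge locally uniformly in $z$, and we obtain
$$|u(z)|+|\partial u(z)|\lesssim\int k_{N-C}(z,w)\,\delta(w)^{-1/2}\|F(w)\|_w\,dV(w).$$
Here $|\partial u|$ is the Euclidean norm. Lemma 2 with $\beta=\alpha+1$ gives
$$\|\delta^{1/2}u\|+\|\delta^{1/2}\partial u\|\lesssim\|f\|.$$

Choose a smooth $(1,0)$ vector field $Y$ and a smooth function $y_0$ on $\overline\Omega$ with $Y\rho+y_0\rho=1$. Then
$$(-\rho)^\alpha=-(\alpha+1)^{-1}Y\bigl((-\rho)^{\alpha+1}\bigr)-y_0(-\rho)^{\alpha+1}.$$
Insert this in $\langle u,g\rangle$ and integrate by parts, using $Y\bar g=0$. A cutoff at depth $t$ produces an error $O(\int_{\delta\le Ct}|u||g|\,d\nu)$, which tends to $0$ because $u,g\in L^2(\nu)$. Hence, for $g\in\mathcal Q$,
$$|\langle X_jf,g\rangle|=|\langle u,g\rangle|\lesssim\int(|u|+|\partial u|)\,|g|\,\delta\,d\nu\lesssim\|f\|\,\|Jg\| .$$
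This is the first estimate in (7).

### Step 2. The measure of a neighbourhood of $Z$

Let $Z'$ be the union of the irreducible components of $Z$ of dimension greater than $d$. It misses Ω. Replace $\mathcal S$ by the coherent sheaf $\bigcup_k(\mathcal S:\mathcal I_{Z'}^k)$. This does not change $\mathcal M$, and it allows us to assume $\dim Z\le d$.

With $\varrho$ as in Lemma 1, put
$$\Delta(y,x)=|\partial\varrho(x)\cdot(y-x)|+|y-x|^2\qquad(x,y\in K).$$
By Taylor's formula, $\Delta$ is symmetric and satisfies the triangle inequality up to constant factors, and $|\varrho(y)-\varrho(x)|\lesssim\Delta(y,x)$. The first estimate in (1), applied at a point of depth $\approx\tau$ within distance $O(\tau)$ of $x$, gives
$$\nu\{y\in\Omega:\Delta(y,x)\le\tau\}\lesssim\tau^\gamma\qquad\text{if }|\varrho(x)|\lesssim\tau .\tag{8}$$

For $z\in\Omega$ define
$$\tau(z)=\delta(z)+\min\Bigl(1,\inf_{x\in Z\cap K}\Delta(x,z)\Bigr).$$
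We claim that
$$\nu\{z:\tau(z)\le\tau\}\lesssim\tau^{\gamma-d}.\tag{9}$$

It suffices to treat small $\tau$. Each $z$ in this set lies within $\Delta$-distance $\tau$ of $Z\cap\{|\varrho|\le C_1\tau\}$. In the latter set, choose a maximal family of points $x_i$ whose ellipsoids
$$E_i=\{y:|y-x_i|_{x_i,\tau}<1\}$$
are disjoint. The $\Delta$-balls of radius $C\tau$ about the $x_i$ cover the set in (9). By (8), it remains to show that there are $O(\tau^{-d})$ points $x_i$.

On each $E_i$ we have $|\varrho|\le C_2\tau$. Let $\phi$ be a smooth convex increasing function on $\mathbb R$ that equals $e^s$ for $s\le C_2$ and is affine for large $s$. The functions $u_\tau=\tau\phi(\varrho/\tau)$ are plurisubharmonic and uniformly bounded on a fixed neighbourhood of $\overline\Omega$. On $E_i$, the Levi form of $u_\tau$ is $\gtrsim\tau|\xi|^2_{x_i,\tau}$.

Let $Z_e$ be the union of the $e$-dimensional components of $Z$, for $1\le e\le d$. If $x_i\in Z_e$, Lelong's lower volume bound in $|\cdot|_{x_i,\tau}$-orthonormal coordinates gives
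$$\int_{Z_e\cap E_i}(dd^cu_\tau)^e\gtrsim\tau^e .$$
By the Chern–Levine–Nirenberg inequality for the closed positive current $[Z_e]$, the sum of these integrals is bounded independently of $\tau$. So $Z_e$ contains $O(\tau^{-e})$ of the points. Since $Z$ has finitely many isolated points in $K$, this proves (9).

### Step 3. The kernel of the quotient

We show that
$$K_{\mathcal Q}(z)\lesssim\tau(z)^{-\gamma}.\tag{10}$$
Write $\tau=\tau(z)$. Since $K_{\mathcal Q}\le K_{A^2}\lesssim\delta^{-\gamma}$, we may assume $\tau\ge2\delta(z)$. Then $\Delta(x,z)\ge\tau/2$ on $Z\cap K$.

Choose $b\in\Omega$ with $\delta(b)\approx\tau$ and $|b-z|\lesssim\tau$. Then $|\cdot|_b\approx|\cdot|_{z,\tau}$ and $\Lambda(z,b)\lesssim1$. For a small fixed $\sigma$, the ellipsoid $E=\{y:|y-z|_b<\sigma\}$ misses $Z$.

Let $\mathcal J=\operatorname{Ann}(\mathcal O^r/\mathcal S)$. The constant $1$ is a section of $\mathcal J$ on $E$. So Proposition 7 gives an element $v$ of a fixed finite-dimensional subspace of $\mathcal J(U)$, with $v(z)=1$ and $|v|\lesssim1$ on $E$. By Lemma 4, $|v(y)|\lesssim\Lambda(y,b)^D$. By (G4),
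$$\omega(y)=v(y)\bigl(\Phi_b(z)/\Phi_b(y)\bigr)^D$$
is a uniformly bounded section of $\mathcal J$ on Ω. The Schwarz lemma for $v$ and the bound for $h_b$ give
$$|1-\omega(y)|^2\lesssim\min(1,|y-z|_b^2)\lesssim\min(1,\Delta(y,z)/\tau)\qquad(y\in\Omega).$$

Let $K_z$ be the scalar weighted Bergman kernel at $z$. Fefferman's expansion, proved for all the weights $(-\rho)^\alpha$ by Engliš [11], gives
$$|K_z(y)|\lesssim(\delta(z)+\Delta(y,z))^{-\gamma}.$$

Fix an integer $l>\gamma$, and let $e_1,\dots,e_r$ be the standard basis of $\mathbb C^r$. Each $(1-(1-\omega)^l)K_ze_i$ belongs to $\mathcal M$. Therefore
$$K_{\mathcal Q}(z)=\sum_i\|P_{\mathcal Q}(K_ze_i)\|^2\le r\int|1-\omega|^{2l}|K_z|^2\,d\nu .$$
Split the integral according to the dyadic size $s$ of $\delta(z)+\Delta(y,z)$. By (8), it is at most a constant times
$$\sum_{s\text{ dyadic}}\min(1,s/\tau)^l\,s^{-\gamma}\lesssim\tau^{-\gamma}.$$
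This proves (10).

Finally, $\tau(z)\ge\delta(z)$, so (9) and (10) give
$$\int_{\delta>t}K_{\mathcal Q}\,d\nu\lesssim\sum_{\tau\ge t,\ \tau\text{ dyadic}}\tau^{-\gamma}\tau^{\gamma-d}\lesssim t^{-d}.$$
This is the second estimate in (7), and Theorem B follows. ∎
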